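# Cluster Distribution in High-Dimensional Percolation: Pointwise Scaling and Universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mean number of clusters with exactly $m$ sites is determined asymptotically in the critical window of bond percolation on high-dimensional tori and on the hypercube. It is given by the scaling function of the infinite-range model, as Rudnick, Nakmahachalasint and Gaspari predicted for lattices. On the torus the formula holds uniformly from the power-law regime through the sizes of the largest clusters. We also obtain convergence of all discrete derivatives and a local limit theorem for the joint law of the largest clusters.

## I. INTRODUCTION

Close to the percolation threshold, the statistics of large clusters are expected to be insensitive to the underlying lattice. A demanding test of this principle is the cluster size distribution $n^c_m$, the mean number of clusters with exactly $m$ sites. Moments, tail probabilities and the generating function

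$$F(p,h)=\sum_m n^c_m e^{-mh} \tag{1.1}$$

at real $h$ all average over many values of $m$. To recover a single coefficient, one needs control of $F$ along the imaginary $h$ axis.

In the infinite-range model, each pair among $N$ sites is joined with probability $(1+tN^{-1/3})/N$. Starting from the Potts partition function, Rudnick, Nakmahachalasint and Gaspari [1] gave a nonrigorous derivation of a formula

$$n^c_m\simeq N^{-2/3}\rho_t(mN^{-2/3}), \tag{1.2}$$

and predicted that it also describes short-range percolation above six dimensions. The infinite-range case is now well understood. Aldous [2] found the limit law of the largest clusters, and Janson and Spencer [3] computed its correlation functions. Van der Hofstad, Kager and Müller [4] proved a local limit theorem. Their argument relies on the enumeration of connected graphs, which is not available on a lattice.

For tori and the hypercube, the orders of magnitude in the critical window were established in [5–7]. Convergence in distribution to Aldous's limit was proved by Blanc-Renaudie, Broutin and Nachmias [8] for the hypercube, and by Blanc-Renaudie and Nachmias [9] for the torus. These theorems determine sums of $n^c_m$ over ranges of length of order $N^{2/3}$. They do not determine individual terms, and would be consistent with all large clusters having even size. Hara and Slade [10,11] obtained the pointwise power law on the infinite nearest-neighbor lattice in high dimensions, where the finite-size function does not appear.

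In this paper we prove the pointwise formula (1.2) on the torus and the hypercube, together with the joint local limit theorem. The main step is an estimate, valid on any graph with mean-field susceptibility and a bounded triangle diagram, which says that $n^c_m$ is smooth on the scale $m$. We use a ghost field to define a backbone and show that the dangling ends attach to it conditionally independently. Each frequency in (1.1) is then damped by dangling ends of the matching size.

Several ingredients have precedents. The ghost field is used as in [12]. Splitting a random graph into a core and what hangs from it is classical [13], and partial resampling gave local limit theorems for giant components in [14]. Our treatment of the highest frequencies is a pattern argument in the spirit of [15]. The entropy argument in Lemma 1(i) is taken from [16,17].

## II. SCALING IN THE CRITICAL WINDOW

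Let $G$ be a finite simple graph with $N$ sites and maximal degree $\Omega$. Each edge is open with probability $p$, independently. Write $\mathcal C(x)$ for the cluster of $x$, and $|\mathcal C_1|\ge|\mathcal C_2|\ge\cdots$ for the ordered cluster sizes. Put

$$\tau_p(x,y)=P_p(x\leftrightarrow y),\qquad \chi_p(x)=E_p|\mathcal C(x)|.$$

Let $n^c_{m_1,\dots,m_r}$ be the mean number of ordered $r$-tuples of distinct clusters with sizes $m_1,\dots,m_r$. We use the Harris and van den Berg–Kesten (BK) inequalities in their standard forms [18].

Fix $t\in\mathbb R$. Let $\zeta_1>\zeta_2>\cdots$ be the lengths of the excursions of $B_s+ts-s^2/2$ above its running minimum, where $B$ is Brownian motion. By [3, Theorem 4.1 and Section 8], the factorial moment densities of the point process $\{\zeta_i\}$ are

$$\rho_t(x_1,\dots,x_r)=\exp\left[-\frac{(x_1+\dots+x_r-t)^3+t^3}{6}\right]\prod_{i=1}^r\frac{\Psi(x_i^{3/2})}{\sqrt{2\pi}\,x_i^{5/2}}. \tag{2.1}$$

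Here $\Psi$ is the moment generating function of the area under a standard Brownian excursion. For $r=1$ this is the rigorous form of the function in (1.2). The formula in [1] has the same exponential, with an Airy-type integral in place of the last factor.

We work with two conditions. The first is convergence in distribution.

**(S)** For some constant $\kappa>0$ and $L=N^{2/3}/\kappa$, the sequence $(|\mathcal C_i|/L)_{i\ge1}$ converges to $(\zeta_i)_{i\ge1}$ in finite-dimensional distributions as $N\to\infty$.

It is known in the following two settings.

* **The torus** [9, Theorem 1.1]. The graph is $\mathbb Z_n^d$ with $n\to\infty$. It has either nearest-neighbor edges with $d$ fixed and large, or spread-out edges of large fixed range with any fixed $d>6$. The parameter is $p=p_c+\kappa' tN^{-1/3}+o(N^{-1/3})$, where $p_c$ is the threshold of the infinite lattice. The constants $\kappa,\kappa'>0$ depend only on the lattice.
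* **The hypercube** [8, Theorem 1.1]. The graph is $\{0,1\}^n$ and $\kappa=1$. The parameter $p$ is chosen so that $N^{-1/3}\chi_p$ equals its limiting value in the infinite-range model at $t$.

The second condition consists of upper bounds. Its constant $A$ need not be small.

**(M)** We have $0<p\le1/2$, and for every site $x$ and every $0<\epsilon\le1$,

$$\chi_{(1-\epsilon)p}(x)\le \frac A\epsilon,\qquad \sum_{y,z}\tau_p(x,y)\tau_p(y,z)\tau_p(z,x)\le A. \tag{2.2}$$

Condition (M) passes to every subgraph with the same $A$. Taking $\epsilon=1/2$ shows that $p\Omega\le4A$.

**Proposition.** *In both settings, (M) holds for large $N$, with $A$ independent of $N$.*

*Proof.* Define $p_*$ by $\chi_{p_*}=\lambda_0N^{1/3}$, with $\lambda_0$ a small constant. The following facts are proved in [5]:

* The triangle sum at $p_*$ is bounded, and $1/2\le\Omega p_*\le2$.
* $\chi_{(1-\epsilon)p_*}\le C/\epsilon$.
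* $\chi_p=O(N^{1/3})$ whenever $p\le p_*(1+O(N^{-1/3}))$.

Our $p$ satisfies the last inequality. On the torus this follows from $|p_c-p_*|=O(N^{-1/3})$ [7, Theorem 2.1]. On the hypercube it follows from $\chi_{(1+\epsilon)p_*}\sim4\epsilon^2N$ for $N^{-1/3}\ll\epsilon\ll1$ [19]. The first bound in (2.2) now follows from the third fact when $\epsilon=O(N^{-1/3})$, and from the second otherwise.

For the triangle sum we may assume $p>p_*$. Obtain the configuration at $p$ by adding edges with probability $\delta=(p-p_*)/(1-p_*)$ to the one at $p_*$. Split an open path at its first added edge. The BK inequality gives the entrywise matrix bound

$$\tau_p\le\tau_{p_*}(I+\delta\,\mathsf A\,\tau_p),$$

where $\mathsf A$ is the adjacency matrix. The matrix $\tau_{p_*}$ is positive semidefinite, since it is an average of block matrices of ones. Hölder's inequality for traces therefore gives

$$\operatorname{tr}\tau_p^3\le(1+\delta\Omega\chi_p)^3\operatorname{tr}\tau_{p_*}^3\le CN.$$

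By transitivity, each diagonal entry of $\tau_p^3$ is at most $C$. ∎

## III. CLUSTER SIZE DISTRIBUTION

Write $\Delta f(m)=f(m+1)-f(m)$.

**Theorem 1.** *Consider the torus, the hypercube, or any sequence of graphs satisfying (S) and satisfying (M) with a fixed $A$. Fix $\delta>0$, $j\ge0$ and $r\ge1$. The following hold as $N\to\infty$, uniformly over all sizes at least $\delta L$.*

*(a) The distribution converges with all its derivatives:*

$$L^{1+j}\,\Delta^j n^c_m=\frac{d^j\rho_t}{dx^j}(m/L)+o(1). \tag{3.1}$$

*(b) With $x_i=m_i/L$,*

$$L^r n^c_{m_1,\dots,m_r}=\rho_t(x_1,\dots,x_r)+o(1).$$

*(c) For $m_1>\dots>m_r$,*

$$L^rP_p\big(|\mathcal C_1|=m_1,\dots,|\mathcal C_r|=m_r\big)=f_t(x_1,\dots,x_r)+o(1),$$

*where $f_t$ is the density of $(\zeta_1,\dots,\zeta_r)$, namely*

$$f_t(x_1,\dots,x_r)=\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{(x_r,\infty)^l}\rho_t(x_1,\dots,x_r,y_1,\dots,y_l)\,dy. \tag{3.2}$$

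*In particular, the total variation distance between $(|\mathcal C_i|)_{i\le r}$ and $(\lceil L\zeta_i\rceil)_{i\le r}$ tends to zero.*

On the torus the formula extends over the whole power-law regime.

**Theorem 2.** *On the torus, for every $m_0(N)\to\infty$ and every fixed $B<\infty$,*

$$n^c_m=(1+o(1))\,\kappa N^{-2/3}\rho_t(\kappa mN^{-2/3})\qquad\text{uniformly for } m_0\le m\le BN^{2/3}. \tag{3.3}$$

Both results rest on the following estimate, which requires neither symmetry nor a scaling limit.

**Theorem 3.** *Suppose that $(G,p)$ satisfies (M). For every site $v$ and all $m\ge1$ and $j\ge0$,*

$$\big|\Delta^jP_p(|\mathcal C(v)|=m)\big|\le C_j\,m^{-3/2-j}, \tag{3.4}$$

*where $C_j$ depends only on $A$ and $j$.*

Subsections A–D prove Theorem 3. In them, constants depend only on $A$ and on their subscripts, and $P=P_p$. Fix $v$ and $m\ge4$, and put

$$\mathcal C=\mathcal C(v),\qquad \mathcal E=\{m/2\le|\mathcal C|\le4m\},\qquad q=p(1-m^{-1/2}).$$

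Color each site green with probability $h$, independently of everything else. Let $\mathcal G$ be the green set and let $\Gamma=\{v\leftrightarrow\mathcal G\}$. The value of $h$ will depend on the frequency under study.

### A. Changing the parameter

**Lemma 1.** *(i) If $p'\le p(1+2n^{-1/2})$, then $P_{p'}(|\mathcal C(x)|\ge n)\le Cn^{-1/2}$ for every $x$. Consequently $P(x\leftrightarrow\mathcal G)\le C\sqrt h$.*

*(ii) If an event $\mathcal H\subset\mathcal E$ is determined by the open edges and colors of $\mathcal C$, then*

$$P_p(\mathcal H)^2\le Cm^{-1/2}P_q(\mathcal H).$$

*Proof.* (i) We may assume $n\ge16$. Put $p_-=p(1-n^{-1/2})$ and $p_+=p(1+2n^{-1/2})$. Let $a_\pm$ be the probabilities of $\{|\mathcal C(x)|\ge n\}$ at these parameters. By (2.2), $a_-\le An^{-1/2}$.

Explore $\mathcal C(x)$ one edge at a time. Under $p_-$, at most $\Omega A\sqrt n$ edges are examined on average. By the chain rule, the relative entropy of the exploration under $p_-$ with respect to $p_+$ is at most

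$$\Omega A\sqrt n\,\frac{(p_+-p_-)^2}{p_+(1-p_+)}\le Cn^{-1/2}.$$

It is at least the relative entropy of the indicator of $\{|\mathcal C(x)|\ge n\}$, which is at least $(a_+-a_-)^2/(2a_+)$. Hence $a_+\le2a_-+Cn^{-1/2}$. The consequence follows from $P(x\leftrightarrow\mathcal G)\le E\min(1,h|\mathcal C(x)|)$.

(ii) Put

$$Z=\frac{p^2}{q}+\frac{(1-p)^2}{1-q}=1+\frac{(p-q)^2}{q(1-q)},\qquad \tilde p=\frac{p^2}{qZ}\le p(1+2m^{-1/2}).$$

For a cluster with $b$ open and $b'$ closed incident edges,

$$[p^b(1-p)^{b'}]^2=Z^{b+b'}\,[q^b(1-q)^{b'}]\,[\tilde p^{\,b}(1-\tilde p)^{b'}].$$

On $\mathcal E$ we have $b+b'\le4m\Omega$, so $Z^{b+b'}\le C$. The Cauchy–Schwarz inequality gives $P_p(\mathcal H)^2\le CP_q(\mathcal H)P_{\tilde p}(\mathcal E)$, and (i) bounds the last factor. ∎

### B. Backbone and dangling ends

Let $S=\mathcal G\cup\{v\}$. The *backbone* $K$ consists of $S$ and all sites joined to $S$ by two edge-disjoint open paths. By Menger's theorem, a site lies outside $K$ exactly when closing at most one edge separates it from $S$.

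For a set $U\supset S$, we have $K=U$ if and only if both of the following hold.

1. Every site of $U\setminus S$ has two edge-disjoint open paths to $S$ inside $U$.
2. Every open cluster of $G-U$ has at most one open edge to $U$.

Indeed, the first condition gives $U\subset K$ and the second gives $K\subset U$. Conversely, every site on the two paths from a backbone site is itself in $K$, which gives the first condition. If a cluster of $G-K$ had two open edges to $K$, no single edge could separate their outer endpoints from $S$. This gives the second.

Call the open clusters of $G-K$ *pieces*. By condition 2, the set $K_v=K\cap\mathcal C$ is the open component of $v$ inside $K$. Let $\partial$ be the set of edges of $G$ between $K_v$ and the complement of $K$. For a piece $D$, let $b_D$ be the number of edges of $\partial$ that meet it. Say that $D$ is *attached* if one of these is open, and write $\xi_D$ for the indicator of this event. Then

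$$|\mathcal C|=|K_v|+\sum_D|D|\,\xi_D. \tag{3.5}$$

Let $\mathcal F_0$ record the colors, the set $K$, and the states of the edges inside $K$. Let $\mathcal F_1$ record, in addition, the states of all other edges outside $\partial$. Both $K_v$ and $\Gamma$ are $\mathcal F_0$-measurable.

**Lemma 2.** *(i) Given $\mathcal F_0$, an increasing event of the edges not inside $K$ has probability at most its probability under independent percolation.*

*(ii) Given $\mathcal F_1$, the $\xi_D$ are independent. Their means $\pi_D$ are zero if $D$ has an open edge to $K\setminus K_v$, and otherwise*

$$\pi_D=\frac{pb_D}{1-p+pb_D}.$$

*Consequently, for real $\theta$,*

$$\big|E[e^{i\theta|\mathcal C|}\mid\mathcal F_1]\big|\le\exp\Big[-\sum_D\pi_D(1-\pi_D)\big(1-\cos(\theta|D|)\big)\Big]. \tag{3.6}$$

*Proof.* Condition 1 involves only edges inside $U$, and condition 2 only the other edges. Given $\mathcal F_0$, those other edges therefore have the product law conditioned on condition 2. This is a decreasing event, so (i) follows from the Harris inequality.

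Given $\mathcal F_1$, condition 2 is a separate constraint for each piece, and these constraints involve disjoint subsets of $\partial$. This proves the independence and the formula for $\pi_D$. Finally, (3.6) follows from (3.5) and the identity $|1-a+ae^{i\phi}|^2=1-2a(1-a)(1-\cos\phi)$. ∎

### C. Size of the backbone

This is the only step that uses the triangle bound.

**Lemma 3.** *For $1/m\le h\le1/2$, $u\ge1$ and every integer $J\ge1$,*

$$P\big(\mathcal E\cap\Gamma\cap\{|K_v|>um\sqrt h\}\big)\le C_J\sqrt h\,u^{-J}.$$

*Proof.* Since $m^{-1/2}\le\sqrt h$, Lemma 1(ii) reduces the claim to showing, for every $J$, that

$$P_q\big(\Gamma\cap\{|K_v|>um\sqrt h\}\big)\le C_J\sqrt h\,u^{-J/2}. \tag{3.7}$$

As $P_q(\Gamma)\le C\sqrt h$, we may assume that $u$ is large in terms of $J$. We work at parameter $q$, write $\tau=\tau_q$, and put

$$\chi=\max_x\chi_q(x)\le A\sqrt m,\qquad \mu=\max_xP_q(x\leftrightarrow\mathcal G)\le C\sqrt h.$$

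A *trail* is a walk that repeats no edge. On $\Gamma$, every $x\in K_v$ lies on an open trail from $v$ to a green site. To see this, take the two paths from $x$ to $S$, which have length zero if $x\in S$. If one ends at $v$ and the other at a green site, concatenate them. If both end at $v$, follow an open path from a green site until it first meets one of them, and reroute that one. If both end at green sites, do the same with a path from $v$.

For a set of sites $H$, define

$$\|H\|^2=\sum_x\Big(\sum_{z\in H}\tau(x,z)\Big)^2=\sum_{z,z'\in H}\tau^2(z,z'),$$

where $\tau^2$ is the matrix square. Then

$$\|H\cup H'\|\le\|H\|+\|H'\|,\qquad |H|\le\|H\|^2,\qquad \|\{z\}\|^2\le A.$$

Put $\ell=\sqrt{um}$. Call a trail *light* if its set of sites satisfies $\|H\|^2\le\ell$, and *heavy* otherwise.

*Heavy trails.* Let $a=\sqrt\ell/(2J)$, which we may assume is at least $\sqrt A$. Cut the sequence of sites of a heavy trail into consecutive segments, ending each segment as soon as its norm reaches $a$. Each segment has norm less than $2a$, so at least $J$ segments are completed.

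From the $i$th segment choose sites $z_i,z_i'$, with $z_i$ first visited in that segment no later than $z_i'$. The sum of $\tau^2(z_i,z_i')$ over these choices is at least $a^2/2$. If the trail is open and runs from $v$ to $\mathcal G$, then for every choice the connections

$$v\leftrightarrow z_1,\quad z_1\leftrightarrow z_1',\quad z_1'\leftrightarrow z_2,\quad\dots,\quad z_J\leftrightarrow z_J',\quad z_J'\leftrightarrow\mathcal G$$

occur disjointly. Set $z_0'=v$. By the Markov and BK inequalities and (2.2), such a trail exists with probability at most

$$\mu\Big(\frac2{a^2}\Big)^J\sum_{z_1,z_1',\dots,z_J,z_J'}\ \prod_{i=1}^J\tau(z'_{i-1},z_i)\,\tau(z_i,z_i')\,\tau^2(z_i,z_i')
\le\mu\Big(\frac{2A\chi}{a^2}\Big)^J\le C_J\sqrt h\,u^{-J/2}. \tag{3.8}$$

*Light trails.* Let $X$ be the set of sites that lie on light open trails from $v$ to $\mathcal G$. Put $\beta=\sqrt{mh}\ge1$. The BK inequality gives $E_q|X|\le\chi\mu\le C\beta$. We claim that for $j\ge1$,

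$$E_q|X|^{j+1}\le Cj^2\ell\beta\;E_q|X|^j. \tag{3.9}$$

Fix $x_1,\dots,x_j$. A *certificate* is a $j$-tuple of light trails of $G$ starting at $v$, the $i$th of which visits $x_i$. It is *valid* if all its edges are open and all its final sites are green. Thus $x_1,\dots,x_j\in X$ exactly when some certificate is valid.

Order the certificates, and condition on a given one being the first valid one. Its set of sites $H$ satisfies $|H|\le j\ell$ and $\|H\|^2\le j^2\ell$. The edge and color variables that it does not use are conditioned only on a decreasing event, namely that the earlier certificates are invalid.

If $x\in X\setminus H$, follow its trail backward from $x$ until it meets $H$, and forward until it meets $H$ or ends. This gives either two disjoint connections from $x$ to $H$, or disjoint connections to $H$ and to a green site outside $H$. Neither uses a variable of the certificate. By the Harris and BK inequalities, the conditional mean of $|X|$ is at most

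$$|H|+\|H\|^2+|H|\chi\mu\le Cj^2\ell\beta.$$

Summing over certificates and over $x_1,\dots,x_j$ proves (3.9).

It follows that $E_q|X|^J\le C_J\ell^{-1}(\ell\beta)^J$. Since $um\sqrt h=\sqrt u\,\ell\beta$, Markov's inequality gives

$$P_q(|X|>um\sqrt h)\le C_Jm^{-1/2}u^{-J/2}.$$

On $\Gamma$ we have $K_v\subset X$ unless there is a heavy open trail from $v$ to $\mathcal G$. Together with (3.8), this proves (3.7). ∎

### D. Inversion of the generating function

Fix a smooth function $g$ with $0\le g\le1$, supported in $[1/2,4]$ and equal to $1$ on $[1,2]$. Define

$$\Phi(\theta)=E\big[g(|\mathcal C|/m)\,e^{i\theta|\mathcal C|}\big].$$

**Lemma 4.** *For $|\theta|\le\pi$ and every $J$, we have $|\Phi(\theta)|\le C_Jm^{-1/2}(1+m|\theta|)^{-J}$.*

*Proof.* Put $T=m|\theta|$. Since $|\Phi|\le P(\mathcal E)\le Cm^{-1/2}$, we may assume that $T$, and hence $m$, exceeds a large constant. Call a quantity *negligible* if it is at most $C_Jm^{-1/2}T^{-J}$ for every $J$.

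Write $g(x)=\int\hat g(y)e^{iyx}dy$, where $\hat g$ decays faster than any power. Suppose that on an event $\mathcal B\in\mathcal F_1$,

$$\big|E[e^{i\theta'|\mathcal C|}\mid\mathcal F_1]\big|\le\eta\qquad\text{whenever }|\theta'-\theta|\le|\theta|/2.$$

Taking $\theta'=\theta+y/m$ and splitting the integral at $|y|=T/2$ gives

$$|\Phi(\theta)|\le P(\mathcal E\setminus\mathcal B)+P(\mathcal B)\big(C\eta+C_JT^{-J}\big). \tag{3.10}$$

We choose $h$ and $\mathcal B$ separately in two ranges of $T$.

**The range $T\le m^{2/3}$.** Set

$$k=\frac1{|\theta|}=\frac mT,\qquad u=T^{1/24},\qquad h=\frac uk,\qquad s=\lceil k/u^6\rceil.$$

Then $k\ge m^{1/3}$, $1/m\le h\le1/2$ and $s\le2k/u^6$. Also

$$P(\Gamma)\le C\sqrt h\le Cm^{-1/2}T. \tag{3.11}$$

Call a piece *good* if $s<|D|\le k$ and $pb_D\le u^6$. The following four steps show that on $\mathcal E$, apart from negligible probability, the attached good pieces contain at least $m/4$ sites.

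*Step 1: large pieces.* Condition on the edge configuration, assumed to lie in $\mathcal E$. List $\mathcal C$ in the depth-first order of a spanning tree rooted at $v$. Divide the list into blocks of length $\lfloor k/2\rfloor$ and a remainder. There are between $1$ and $12T$ blocks, and each has no green site with probability at most $e^{-u/3}$. Since $P(\mathcal E)\le Cm^{-1/2}$, every block contains a green site apart from negligible probability. In that case $\Gamma$ occurs.

An attached piece hangs from a bridge, so it is an interval of the list. It contains no green site, and hence no whole block. It therefore has at most $k$ sites.

*Step 2: the backbone.* By Lemma 3, apart from negligible probability,

$$|K_v|\le u^2m/\sqrt k\le m/8. \tag{3.12}$$

The second inequality holds because $u^2/\sqrt k\le m^{-1/9}$. Since $|\partial|\le\Omega|K_v|$, we then have

$$p|\partial|s^{-1/2}\le Cu^5T. \tag{3.13}$$

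In the next two steps we condition on $\mathcal F_0$ and assume $\Gamma$ and (3.12). By (3.11), a conditional probability of at most $e^{-cT}$ makes a negligible contribution.

*Step 3: small pieces.* For $e\in\partial$, let $Y_e=\min(|D|,s)$ if $e$ is open and leads to the piece $D$, and let $Y_e=0$ if $e$ is closed. Distinct open edges of $\partial$ lead to distinct pieces. So for distinct edges $e_i$ and integers $n_i\ge1$, the event that $Y_{e_i}\ge n_i$ for all $i$ implies the disjoint occurrence of the increasing events

$$\{e_i\text{ is open, and its outer end is connected in }G-K\text{ to at least }n_i\text{ sites}\}.$$

By Lemma 2(i), the BK inequality and Lemma 1(i), its conditional probability is at most $\prod_iCp\,n_i^{-1/2}$.

Now $\exp(Y_e/s)\le1+(3/s)\sum_{n=1}^s\mathbf 1\{Y_e\ge n\}$. Expanding the product over $e$ and using (3.13), we obtain

$$E\Big[\exp\Big(\sum_eY_e/s\Big)\,\Big|\,\mathcal F_0\Big]\le(1+Cps^{-1/2})^{|\partial|}\le\exp(Cu^5T).$$

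Since $m/s\ge u^6T/2$, the conditional probability that $\sum_eY_e>m/16$ is at most $e^{-T}$. Outside that event, the attached pieces with $|D|\le s$ contain at most $m/16$ sites.

*Step 4: pieces with many contacts.* Let $R$ count the pieces with $|D|>s$ and $pb_D>u^6$. Each ordered $j$-tuple of distinct such pieces supplies at least $(u^6/p)^j$ tuples of edges of $\partial$ whose outer ends lie in distinct pieces larger than $s$. The same three inequalities as in Step 3 give

$$j!\,P(R\ge j\mid\mathcal F_0)\le\big(Cp|\partial|s^{-1/2}u^{-6}\big)^j\le(CT/u)^j.$$

Taking $j=\lceil T/16\rceil$ shows that $R<T/16$, except with conditional probability at most $e^{-T}$. By Step 1, the attached pieces counted by $R$ then contain at most $kT/16=m/16$ sites.

These steps leave at least $m/2-m/8-m/16-m/16=m/4$ sites in attached good pieces, as claimed. Now define

$$W=\sum_{D\text{ good}}|D|\pi_D,\qquad \mathcal B=\Gamma\cap\{W\ge m/16\}\in\mathcal F_1.$$

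If $W<m/16$, Lemma 2(ii) and the exponential Markov inequality give

$$P\Big(\sum_{D\text{ good}}|D|\xi_D\ge m/4\,\Big|\,\mathcal F_1\Big)\le\exp\big[(e-1)W/k-T/4\big]\le e^{-T/8}.$$

Hence $P(\mathcal E\setminus\mathcal B)$ is negligible.

For a good piece and $|\theta'-\theta|\le|\theta|/2$, we have $|\theta'||D|\le3/2$. Therefore

$$1-\cos(\theta'|D|)\ge\frac{c|D|^2}{k^2}\ge\frac{c|D|}{ku^6},\qquad\text{and also}\qquad 1-\pi_D\ge\frac1{3u^6}.$$

On $\mathcal B$, the sum in (3.6) at $\theta'$ is thus at least $cW/(ku^{12})\ge c\sqrt T$. We may take $\eta=e^{-c\sqrt T}$, and (3.10) and (3.11) show that $\Phi(\theta)$ is negligible.

**The range $m^{2/3}<T\le\pi m$.** Here it suffices to prove a bound smaller than every power of $m$. Take $h=1/2$.

Explore $\mathcal C$ depth first, examining one edge at a time. When a site other than $v$ is discovered, all its previously examined edges are closed except the one from its parent. It is therefore a leaf with conditional probability at least $(1-p)^\Omega\ge e^{-8A}$, and whether it is a leaf is known by the next discovery. So on $\mathcal E$ the first $\lceil m/2\rceil$ sites include at least $cm$ leaves, except with probability $e^{-cm}$.

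Each discovered site has at least $n$ children with conditional probability at most $(4A)^n/n!$. Take $n=\lceil m^{1/6}\rceil$. Apart from negligible probability, we can then select $cm^{5/6}$ leaves with distinct parents.

Independently for each selected leaf, with probability $1/4$ it is not green and its parent is green. It is then an attached piece of size one. Apart from negligible probability, there are consequently at least $m^{4/5}$ such pieces on $\mathcal E$. Put

$$\mathcal B=\Big\{\sum_{|D|=1}\pi_D\ge m^{4/5}/4\Big\}.$$

Off $\mathcal B$, the conditional probability given $\mathcal F_1$ of having that many is at most $\exp(-m^{4/5}/2)$. Hence $P(\mathcal E\setminus\mathcal B)$ is negligible.

A piece of size one has $b_D\le\Omega$, so $1-\pi_D\ge c$. Moreover $m^{-1/3}/2\le|\theta'|\le3\pi/2$, so $1-\cos\theta'\ge cm^{-2/3}$. By (3.6) we may take $\eta=\exp(-cm^{2/15})$ in (3.10). This completes the proof. ∎

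*Proof of Theorem 3.* We may assume $m\ge\max(4,j)$. Since $g(n/m)=1$ for $m\le n\le m+j$, Fourier inversion gives

$$\Delta^jP(|\mathcal C|=m)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-im\theta}(e^{-i\theta}-1)^j\,\Phi(\theta)\,d\theta.$$

By Lemma 4, the modulus is at most

$$C_jm^{-1/2}\int_{-\infty}^\infty|\theta|^j(1+m|\theta|)^{-j-2}d\theta\le C_jm^{-3/2-j}.\qquad∎$$

### E. The scaling function

*Proof of Theorem 1.* We have $n^c_m=m^{-1}\sum_vP(|\mathcal C(v)|=m)$. Theorem 3 and the product rule for differences give

$$|\Delta^jn^c_m|\le C_jNm^{-5/2-j}. \tag{3.14}$$

The same bound holds on every subgraph of $G$.

Given that disjoint sets $U_2,\dots,U_r$ are clusters, the rest of the graph carries independent percolation. Hence

$$n^c_{m_1,\dots,m_r}=\sum_{|U_i|=m_i}P(U_2,\dots,U_r\text{ are distinct clusters})\;n^c_{m_1}(G-U_2-\dots-U_r).$$

Let $\Delta_i$ be the difference in $m_i$. By induction, symmetry and the relation $N=(\kappa L)^{3/2}$,

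$$L^rn^c_{m_1,\dots,m_r}\le\prod_{l=1}^rCx_l^{-5/2},\qquad
L^{r+1}|\Delta_in^c_{m_1,\dots,m_r}|\le x_i^{-1}\prod_{l=1}^rCx_l^{-5/2}, \tag{3.15}$$

with $C$ independent of $r$. After interpolation, the functions $L^rn^c_{m_1,\dots,m_r}$ of $(x_1,\dots,x_r)$ are therefore uniformly bounded and equicontinuous on compact subsets of $(0,\infty)^r$.

Let $\varphi$ be continuous with compact support in $(0,\infty)^r$. Consider the sum of $\varphi$ over the rescaled sizes of ordered $r$-tuples of distinct clusters. By (S), and because $\zeta_i\to0$, it converges in distribution to the corresponding sum for $\{\zeta_i\}$. By (3.15), the number of clusters larger than $\delta L$ has bounded moments of all orders, for each $\delta>0$. The sums are thus uniformly integrable, and their means converge to $\int\varphi\rho_t$.

Every locally uniform subsequential limit is therefore $\rho_t$. The Arzelà–Ascoli theorem gives (b) on compact sets. The first bound in (3.15), which the limit inherits, extends it to all $x_i\ge\delta$.

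For (a), inequality (3.14) makes the interpolations of $L^{1+j}\Delta^jn^c_m$ locally bounded and equicontinuous for every $j$. Their simultaneous subsequential limits $\psi_j$ satisfy $\psi_0=\rho_t$ and $\psi_j(y)-\psi_j(x)=\int_x^y\psi_{j+1}$. So $\psi_j$ is the $j$th derivative of $\rho_t$. Uniformity at large $m/L$ again follows from (3.14).

For (c), consider the event that there is exactly one cluster of each size $m_1,\dots,m_r$ and that all other clusters are smaller than $m_r$. By inclusion–exclusion, its probability is

$$\sum_{l\ge0}\frac{(-1)^l}{l!}\sum_{k_1,\dots,k_l\ge m_r}n^c_{m_1,\dots,m_r,k_1,\dots,k_l}.$$

This differs from the probability in (c) by at most $n^c_{m_1,\dots,m_r,m_r}=O(L^{-r-1})$.

After multiplication by $L^r$, the $l$th term is bounded by $C_\delta^{\,r+l}/l!$. By (b) and (3.15), it converges uniformly to the $l$th term of (3.2). The same inclusion–exclusion, applied to $\{\zeta_i\}$, identifies (3.2) as the density of its $r$ largest points. The total variation statement follows from Scheffé's lemma. ∎

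### F. The power-law regime

*Proof of Theorem 2.* Let $M_p(h)=E_p[1-e^{-h|\mathcal C(0)|}]$, where $h$ is now the variable in (1.1). Superscripts $\mathbb T$ and $\mathbb Z$ distinguish the torus from the infinite lattice. We use three published facts.

1. $M^{\mathbb Z}_{p_c}(h)\sim\alpha\sqrt h$ as $h\downarrow0$, for some $\alpha>0$. This is [10, Theorem 1.1] at zero wave vector, integrated in $h$.
2. On both graphs, $(1-p)\partial_pM\le\Omega M\partial_hM$ [12,5].
3. The cluster size on the torus is stochastically dominated by that on the lattice [6, Proposition 2.1]. Moreover, for $p'\le p_c-N^{-1/3}$,
$$\chi^{\mathbb Z}_{p'}\le \frac{C}{p_c-p'},\qquad \chi^{\mathbb Z}_{p'}-\chi^{\mathbb T}_{p'}\le CN^{-1/3}\big(\chi^{\mathbb Z}_{p'}\big)^2.$$
These bounds are in [7, Section 2]. The second combines the susceptibility comparison from [6] with [7, Lemma 2.3], which bounds a sum that is increasing in $p'$.

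Suppose that $h\to0$ and $hN^{2/3}\to\infty$. Fix $\epsilon>0$ and put $p'=p_c-\epsilon\sqrt h$, so that $p'\le p$ for large $N$. By the third fact,

$$0\le M^{\mathbb Z}_{p'}(h)-M^{\mathbb T}_{p'}(h)\le h\big(\chi^{\mathbb Z}_{p'}-\chi^{\mathbb T}_{p'}\big)\le C\epsilon^{-2}N^{-1/3}=o(\sqrt h).$$

We have $M\le C\sqrt h$ on the torus at all parameters up to $p$, by Lemma 1. The same bound holds on the lattice up to $p_c$, by the first fact. Concavity gives $\partial_hM\le M/h$, so the second fact yields $\partial_pM\le C$ in these ranges.

Moving from $p'$ to $p$ on the torus, or from $p'$ to $p_c$ on the lattice, therefore changes $M$ by at most $C\epsilon\sqrt h+o(\sqrt h)$. Since $\epsilon$ is arbitrary,

$$M^{\mathbb T}_p(h)\sim\alpha\sqrt h. \tag{3.16}$$

Now take any sequence with $m\to\infty$ and $m/L\to0$. Define $\phi_N(n/m)=m^{3/2}P(|\mathcal C(0)|=n)$ and interpolate. By Theorem 3, these functions are bounded by $Cx^{-3/2}$ and are locally equicontinuous. Applying (3.16) with $h=\sigma/m$, dominated convergence shows that every subsequential limit $\phi$ satisfies

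$$\int_0^\infty(1-e^{-\sigma x})\,\phi(x)\,dx=\alpha\sqrt\sigma\qquad(\sigma>0).$$

Differentiating in $\sigma$ and using uniqueness of Laplace transforms gives $\phi(x)=\alpha x^{-3/2}/(2\sqrt\pi)$. At $x=1$ this says

$$n^c_m\sim\frac{\alpha}{2\sqrt\pi}\,Nm^{-5/2}.$$

By (2.1), $\rho_t(x)\sim(2\pi)^{-1/2}x^{-5/2}$ as $x\downarrow0$. The ratio $Ln^c_m/\rho_t(m/L)$ thus tends to the same constant, $\alpha\kappa^{3/2}/\sqrt2$, along every such sequence. By Theorem 1(a), the ratio tends to $1$ if $m/L\to0$ slowly enough. So the constant is $1$.

Theorem 1(a) also covers sequences for which $m/L$ has a positive finite limit. Every sequence in the range of (3.3) has a subsequence of one of these two kinds, which proves the uniformity. ∎

The convergence of derivatives carries the shape of the scaling function over to the finite lattice. On any compact interval where $\rho_t'$ does not vanish, the corresponding terms $n^c_m$ are strictly monotone for large $N$. Near any nondegenerate maximum $x_0$ of $\rho_t$, they are strictly concave and peak at $m=(x_0+o(1))L$. A peak of $\rho_t$ is the feature that [1] associates with the emerging spanning cluster.

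The proof gives no rate of convergence, because none is assumed in (S). For nearest-neighbor lattices it also inherits from [9] the requirement that the dimension be large. For sufficiently spread-out periodic lattices, it establishes the pointwise mean-field distribution in every dimension above six.

## REFERENCES

[1] J. Rudnick, P. Nakmahachalasint and G. Gaspari, *Cluster distribution in mean-field percolation: scaling and universality*, arXiv preprint (June 1997).

[2] D. Aldous, Ann. Probab. **25**, 812 (1997).

[3] S. Janson and J. Spencer, Combin. Probab. Comput. **16**, 631 (2007); arXiv:math/0505529.

[4] R. van der Hofstad, W. Kager and T. Müller, Electron. Commun. Probab. **14**, 122 (2009).

[5] C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer, Random Struct. Algorithms **27**, 137 (2005); Ann. Probab. **33**, 1886 (2005).

[6] M. Heydenreich and R. van der Hofstad, Commun. Math. Phys. **270**, 335 (2007).

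[7] M. Heydenreich and R. van der Hofstad, Probab. Theory Relat. Fields **149**, 397 (2011); arXiv:0903.4279.

[8] A. Blanc-Renaudie, N. Broutin and A. Nachmias, *The scaling limit of critical hypercube percolation*, arXiv:2401.16365.

[9] A. Blanc-Renaudie and A. Nachmias, *Critical percolation on the discrete torus in high dimensions*, arXiv:2512.19672.

[10] T. Hara and G. Slade, J. Stat. Phys. **99**, 1075 (2000); arXiv:math-ph/9903042.

[11] T. Hara and G. Slade, J. Math. Phys. **41**, 1244 (2000); arXiv:math-ph/9903043.

[12] M. Aizenman and D. J. Barsky, Commun. Math. Phys. **108**, 489 (1987).

[13] B. Pittel and N. C. Wormald, J. Combin. Theory Ser. B **93**, 127 (2005).

[14] M. Behrisch, A. Coja-Oghlan and M. Kang, Combin. Probab. Comput. **23**, 331 (2014).

[15] N. Madras, Ann. Comb. **3**, 357 (1999); arXiv:math/9902161.

[16] V. Dewan and S. Muirhead, Probab. Theory Relat. Fields **185**, 41 (2023).

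[17] T. Hutchcroft, J. Stat. Phys. **189**, 6 (2022).

[18] G. Grimmett, *Percolation*, 2nd ed. (Springer, Berlin, 1999).

[19] R. van der Hofstad and A. Nachmias, J. Eur. Math. Soc. **19**, 725 (2017).
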